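\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\A{\mathbf{A}}
\def\OL{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\ad{\mathrm{ad}}
\def\Frob{\mathrm{Frob}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\Tor{\mathrm{Tor}}
\def\rhobar{\overline{\rho}}
\def\Rbar{\overline{R}}
\def\Qbar{\overline{\Q}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Non-Eisenstein torsion for $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
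\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real or imaginary CM field whose maximal totally real subfield has degree~$d$, and let $n \ge 2$. For a compact open subgroup $K \subset \PGL_n(\A_F^{\infty})$, put
$$Y(K) = \PGL_n(F) \backslash \PGL_n(\A_F)/K K_{\infty},$$
where $K_{\infty} \subset \PGL_n(F \otimes \R)$ is maximal compact. Let $l_0 = d(n-1)$ if $F$ is imaginary and $l_0 = d \lfloor (n-1)/2 \rfloor$ if $F$ is real, and define $q_0$ by $2q_0 + l_0 = \dim Y(K)$. Grant, to begin with, the conjectures of~\cite{CG}. The localization of $H_{q_0}(Y(K),\Z_p)$ at a non-Eisenstein maximal ideal is then governed by a Galois deformation ring, which has a presentation with $l_0$ more relations than variables. When $l_0 = 0$, one expects this ring to be flat and the homology to be torsion free. For compact unitary Shimura varieties and generic maximal ideals, the absence of torsion is a theorem of Caraiani and Scholze~\cite{CS}. When $l_0 > 0$, the equations are overdetermined, and one expects solutions in characteristic zero to be rare and torsion to be common. This expectation accounts for much of the interest of Ash's conjecture~\cite{Ash} and Scholze's theorem~\cite{Sch} on Galois representations attached to torsion classes.

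\medskip

A count of relations does not produce any torsion, since the ring might be~$\Z_p$. Leaving the conjectures aside, one may therefore ask whether, for given $n$ and~$p$, non-Eisenstein $p$-torsion exists at some level prime to~$p$, and how much of it there can be. Torsion has been found by machine in small rank~\cite{Sen,AGMY}. We prove that it exists in every rank, in unbounded amounts, and with a prescribed residual Galois representation.

Let $\pi$ be a regular algebraic cuspidal representation of $\PGL_n(\A_F)$ of weight zero and conductor~$\n$, and let $K = K_0(\n)$ be the level of its new vector. Let $\lambda \mid p$ be a prime of its coefficient field, with completed ring of integers~$\OL$, uniformizer~$\varpi$ and residue field~$k$. Let $\rhobar: G_F \rightarrow \GL_n(k)$ be the associated semisimple representation~\cite{HLTT,Sch}. At any level, $\m$ denotes the corresponding maximal ideal of the algebra of Hecke operators prime to $p$ and to the level. We say that $\lambda$ is \emph{admissible} if:
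\begin{enumerate}
\item \label{h:p} $p > n+1$, and $p$ is unramified in $F$ and prime to~$\n$.
\item \label{h:big} The eigenprojections of the elements of $\rhobar(G_{F(\zeta_p)})$ with $n$ distinct eigenvalues span $M_n(\overline{k})$.
\item \label{h:tau} There is $\tau \in G_F \smallsetminus G_{F(\zeta_p)}$ such that $\rhobar(\tau)$ is scalar.
\item \label{h:local} $H^0(F_v,\ad^0 \rhobar(1)) = 0$ for all $v \mid \n$.
\end{enumerate}
Condition~(\ref{h:big}) holds if $\rhobar(G_{F(\zeta_p)})$ is enormous in the sense of~\cite{ACC}. It implies that $\rhobar$ is absolutely irreducible, that is, that $\m$ is non-Eisenstein. Our main result is as follows.

\begin{theorem} \label{theorem:main}
Suppose that $l_0 > 0$, that $\lambda$ is admissible, and that $p$ exceeds a bound depending only on~$\pi$. Then there is a constant $C$ with the following property. For every $N \ge 1$, there is an open subgroup $K_N \subset K$, of level prime to $p$ and of index at most $p^{CN}$, such that
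$$\dim_k H_{q_0}(Y(K_N),\OL)_{\m}[\varpi] \ge p^N - 1.$$
More precisely, $H_{q_0}(Y(K_N),\OL)_{\m}$ has a Hecke stable direct summand which has rank one over $\OL$ and needs at least $p^N$ generators as an $\OL$-module.
\end{theorem}

For the remaining admissible primes, we prove a qualitative statement.

\begin{theorem} \label{theorem:all}
Suppose that $l_0 > 0$ and that $\lambda$ is admissible. Then $\dim_k H_*(Y(K'),\OL)_{\m}[\varpi]$ is unbounded as $K'$ runs over the open subgroups of $K$ of level prime to~$p$.
\end{theorem}

Symmetric powers of modular forms satisfy the hypotheses, and give the following.

\begin{corollary} \label{cor:main}
Suppose that $l_0 > 0$. For every prime $p > 2n$ unramified in~$F$, the non-Eisenstein $p$-torsion in $H_*(Y(K'),\Z_p)$ has unbounded rank as $K'$ runs over levels prime to~$p$. For all $p$ large in terms of $F$ and~$n$, the conclusion of Theorem~\ref{theorem:main} holds for some $\pi$ and~$\lambda$.

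In particular, let $n \ge 3$ and let $p$ be large in terms of~$n$. There are $c > 0$ and congruence subgroups $\Gamma \subset \SL_n(\Z)$, of level prime to $p$ and of arbitrarily large index, such that the non-Eisenstein part of $H_{\lfloor n^2/4 \rfloor}(\Gamma,\Z)[p]$ has dimension at least $[\SL_n(\Z):\Gamma]^c$.
\end{corollary}

The covers we use are ramified at Taylor--Wiles primes. The characters of inertia at these primes map the deformation space of $\rhobar$ to a formal torus, and cusp forms lie over torsion points. If there were no torsion in homology, there would be so many cusp forms that the image would have to look like a subtorus. We choose the primes so that the image is curved, in a way which is visible modulo $p$ and to second order (Theorem~\ref{theorem:curved}). The curvature comes from the Lie bracket on~$\ad^0 \rhobar$.

Several ideas are borrowed. Calegari--Mazur~\cite{CM} and Serban~\cite{Ser2} rule out classical points on particular Hida families of Bianchi forms by showing that the support in weight space has the wrong shape. The first order position of the deformation space in the torus is the subject of Venkatesh's reciprocity law~\cite{Ven}. The use of auxiliary primes to adjust obstructions goes back to Ramakrishna~\cite{Ram}. The control of the homology at level $K$ for large $p$ is an argument of Calegari, Geraghty and Harris~\cite{CGH}.

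We do not use Galois representations attached to torsion classes, nor any conjecture on the vanishing of homology. We do use local--global compatibility at $p$ in characteristic zero, from the recent preprint~\cite{AHTW}. Our classes have the same Hecke eigenvalues modulo $\varpi$ as~$\pi$, so the method does not produce residual representations which fail to come from characteristic zero.

\section{Relation with the growth of torsion}

Bergeron and Venkatesh~\cite{BV} conjecture that the torsion in the homology of a cocompact congruence tower grows exponentially with the index when $l_0 = 1$, and subexponentially otherwise. They prove exponential growth when $l_0 = 1$ for strongly acyclic coefficients, and there are extensions to non-compact quotients; see~\cite{MR,Ber} and the references there. These arguments compute an alternating product of orders of torsion groups by means of analytic torsion. They exclude trivial coefficients, and they do not isolate a prime $p$ or a maximal ideal of the Hecke algebra. When $l_0 \ge 2$, as for $\SL_n(\Z)$ with $n \ge 5$, the main term vanishes. The theory of completed cohomology~\cite{CE} does concern a fixed prime~$p$, but along towers whose level is divisible by growing powers of~$p$.

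Ash, Gunnells, McConnell and Yasaki~\cite[\S1]{AGMY} ask for which groups the torsion can be large, how fast it grows with trivial coefficients, and whether small primes occur in it with large exponents. Corollary~\ref{cor:main} shows that, for $\PGL_n$ over $F$ with any positive value of~$l_0$, every large prime occurs with an exponent which is at least a power of the index, along a suitable sequence of levels. In particular, the order of the non-Eisenstein torsion is not bounded by any polynomial in the index. We know of no earlier proof that such torsion is non-zero for general~$n$. Our exponent $c$ is small and depends on~$p$, and our levels are special, so the result says nothing about the limit in the conjecture of~\cite{BV}.

\section{Taylor--Wiles Primes}

Fix $\pi$ and an admissible~$\lambda$. After an unramified extension of~$\OL$, we may assume that $k$ contains the eigenvalues of all elements in the image of~$\rhobar$. Let $S$ be the set of places dividing $p \n \infty$, let $q_v$ be the norm of a finite place~$v$, and let $\epsilon$ be the cyclotomic character. Put $W = \ad^0 \rhobar$. Since $p \nmid n$, the trace form on $W$ is perfect and the Lie algebra $W$ has trivial centre.

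\subsection{Galois Cohomology}

A \emph{Taylor--Wiles prime of level $N$} is a place $v \notin S$ such that $q_v \equiv 1 \bmod p^N$ and $\rhobar(\Frob_v)$ has distinct eigenvalues, together with an ordering $\alpha_{v,1},\ldots,\alpha_{v,n}$ of these eigenvalues. Every lift of $\rhobar|_{G_{F_v}}$ is then a sum of characters $\chi_1,\ldots,\chi_n$, ordered accordingly. We fix a generator $\gamma_v$ of the $p$-part of $(\OL_F/v)^{\times}$, and view it as an element of the abelianized inertia group by class field theory.

Let $Q$ be a finite set of such primes. A deformation of $\rhobar$ is \emph{of type $Q$} if it has determinant $\epsilon^{n(1-n)/2}$, is unramified outside $S \cup Q$, is Fontaine--Laffaille of weights $0,\ldots,n-1$ at the places above~$p$, and if $\chi_1 \chi_2, \chi_3, \ldots, \chi_n$ are unramified for each $v \in Q$. No condition is imposed at~$\n$. Let $R_Q$ be the universal deformation ring of type~$Q$. Call a finite local $k$-algebra with residue field $k$ \emph{short} if the cube of its maximal ideal is zero. On such an algebra, $\log(1+x) = x - x^2/2$ is a homomorphism. Let $\Rbar_Q$ be the largest short quotient of~$R_Q$. For $v \in Q$, put
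$$\psi_v = \chi_1(\gamma_v) \in R_Q^{\times}, \qquad z_v = \log \psi_v \in \Rbar_Q.$$

Each local condition is unobstructed on short algebras. Above $p$, this is~\cite[\S2.4.1]{CHT}. At~$\n$, it follows from~(\ref{h:local}). At~$Q$, it holds because $(1+x)^p = 1$ for every $x$ in the maximal ideal of a short algebra. If $\LL_v \subset H^1(F_v,W)$ is the tangent space of the local condition, then $\dim \LL_v - \dim H^0(F_v,W)$ equals $[F_v:\Q_p]n(n-1)/2$, $0$ and $1$ in these three cases. The dimension of $H^0(F_v,W)$ is $n^2-1$ at a complex place, and at least $\lceil n^2/2 \rceil - 1$ at a real place.

Write $H^1_Q(W)$ for the Selmer group and $H^1_{Q^{\perp}}(W(1))$ for the dual Selmer group. When $H^1_{Q^{\perp}}(W(1)) = 0$, the Greenberg--Wiles formula and the usual obstruction theory give the following.
\begin{enumerate}[(S1)]
\item $g(Q) := \dim H^1_Q(W) \le |Q| - l_0$.
\item Deformations of type $Q$ lift along every surjection of short algebras.
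\item For any further Taylor--Wiles prime~$w$, the dual Selmer group for $Q \cup \{w\}$ vanishes, and $H^1_{Q \cup \{w\}}(W)$ contains a class which is ramified at~$w$.
\end{enumerate}
By (S1), the $z_v$ satisfy at least $l_0$ independent linear relations to first order. We show that $Q$ can be chosen so that none of them survives to second order.

\begin{theorem} \label{theorem:curved}
There is a constant $C$ such that, for every $N \ge 1$, there is a set $Q$ of Taylor--Wiles primes of level $N$ with the following properties:
\begin{enumerate}
\item $|Q| \le C$ and $\prod_{v \in Q} q_v \le p^{CN}$.
\item $1 \le g(Q) \le |Q| - l_0$.
\item The elements $z_v \in \Rbar_Q$, for $v \in Q$, are linearly independent over~$k$.
\end{enumerate}
\end{theorem}

Fix~$N$, and let $H = \ker \rhobar \cap G_{F(\zeta_{p^N})}$. A \emph{regular element} is an element $\sigma \in G_{F(\zeta_{p^N})}$ such that $\rhobar(\sigma)$ has distinct eigenvalues, together with an ordering of them. If $e_1,\ldots,e_n$ are the eigenprojections, we put $\theta(\sigma) = e_1 - e_2 \in W$. We shall use two facts.
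\begin{enumerate}[(i)]
\item \emph{The $\theta(\sigma)$ span~$W$.} A matrix with distinct eigenvalues has order prime to~$p$, so $F(\zeta_p)$ may be replaced by $F(\zeta_{p^N})$ in condition~(\ref{h:big}). Now use the identity $n e_i = 1 + \sum_j (e_i - e_j)$.
\item \emph{Restriction to $H$ is injective on $H^1(F,W(1))$.} Indeed, $\tau$ is central in $G_F/H$ and acts on $W(1)$ by the scalar $\overline{\epsilon}(\tau) \ne 1$, so $H^1(G_F/H,W(1)) = 0$.
\end{enumerate}

\begin{lemma} \label{lemma:kill}
Suppose that $H^1_{Q^{\perp}}(W(1)) = 0$, and that the values $c(h)$, for $c \in H^1_Q(W)$ and $h \in H$, span~$W$. Let $\sum_{v \in Q} \mu_v z_v = 0$ be a non-trivial $k$-linear relation in~$\Rbar_Q$. Then there are a regular element $\sigma$ and a Galois extension $M/F$, unramified outside $S \cup Q$ and of degree bounded in terms of $n$ and~$k$, with the following property. If $w \notin S \cup Q$ has Frobenius $\sigma$ in $M(\zeta_{p^N})$, then
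$$\sum_{v \in Q} \mu_v z_v + \mu_w z_w \ne 0 \quad \text{in } \Rbar_{Q \cup \{w\}}, \quad \text{for every } \mu_w \in k.$$
\end{lemma}

\begin{proof}
Let $D = k[\eta]/\eta^2$. Take $c_1 \in H^1_Q(W)$, to be chosen below, and put $\rho_1 = (1 + \eta c_1)\rhobar$ and $W_1 = \ad^0 \rho_1$. A class $c$ with coefficients in $W_1$ defines a deformation $(1 + \delta c)\rho_1$ over the short algebra $D[\delta]/\delta^2$. Let $\LL_v(\rho_1) \subset H^1(F_v,W_1)$ be the $D$-submodule of classes for which this deformation satisfies the local condition at~$v$, and let $H^1_Q(W_1)$ be the resulting Selmer group. Since the local conditions are unobstructed, $\LL_v(\rho_1)$ surjects onto~$\LL_v$. For $v \in Q$, the coefficient of $\delta$ in the value of $z_v$ is a surjective $D$-linear map
$$\partial_v: \LL_v(\rho_1) \rightarrow D.$$
The given relation implies that $\sum \mu_v \partial_v$ vanishes on $H^1_Q(W_1)$. Since $D$ is self-injective, this functional on $\bigoplus_{v \in S \cup Q} \LL_v(\rho_1)$ extends to a functional on $\bigoplus_{v \in S \cup Q} H^1(F_v,W_1)$ which kills the image of $H^1(G_{F,S \cup Q},W_1)$. By Poitou--Tate duality, there is therefore a class $y_1 \in H^1(G_{F,S \cup Q},W_1(1))$ such that, for all $c \in \LL_v(\rho_1)$,
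\begin{equation} \label{eq:pair}
\langle c, y_1 \rangle_v = \begin{cases} \mu_v \partial_v(c), & v \in Q, \\ 0, & v \in S. \end{cases}
\end{equation}
Here the local pairings take values in~$D$. The reduction $y$ of $y_1$ modulo $\eta$ satisfies the same equations on the spaces~$\LL_v$. Hence $y$ is non-zero. As the dual Selmer group vanishes, these equations determine~$y$, so $y$ does not depend on~$c_1$.

We now choose~$c_1$. By~(ii), there is $h' \in H$ with $y(h') \ne 0$. As $W$ has trivial centre, the spanning hypothesis gives $c_1 \in H^1_Q(W)$ and $h \in H$ with $[c_1(h),y(h')] \ne 0$. The commutator $u = h h' h^{-1} h'^{-1}$ lies in $H \cap \ker \rho_1$, and the cocycle identity applied to $hh' = uh'h$ gives
$$y_1(u) = (h-1) y_1(h') - (h'-1) y_1(h) = \eta \bigl( [c_1(h),y(h')] - [c_1(h'),y(h)] \bigr).$$
Replacing $h$ by $\tau h \tau^{-1}$ fixes the first bracket and multiplies the second by $\overline{\epsilon}(\tau) \ne 1$. We may thus assume that $y_1(u) = \eta x$ with $0 \ne x \in W$.

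For a regular element~$\sigma$, let $\theta_1(\sigma) \in W_1$ be the lift of $\theta(\sigma)$ formed from the eigenprojections of $\rho_1(\sigma)$, and put
$$\varphi(\sigma) = \tr \bigl( \theta_1(\sigma) y_1(\sigma) \bigr) \in D.$$
By~(i), we can choose $\sigma$ with $\tr(\theta(\sigma) x) \ne 0$. Then $\varphi(u \sigma) - \varphi(\sigma) = \eta \tr(\theta(\sigma) x)$ is a non-zero multiple of~$\eta$. After replacing $\sigma$ by $u \sigma$ if necessary, we have $\varphi(\sigma) \notin k$. Let $M$ be the field cut out by $\rho_1$, $\overline{\epsilon}$ and~$y_1$, and let $w$ be as in the statement.

By (S3), there is $c_2 \in H^1_{Q \cup \{w\}}(W)$ ramified at~$w$. By (S2), the deformation $(1 + \eta c_1 + \delta c_2)\rhobar$ over $k[\eta,\delta]/(\eta,\delta)^2$ lifts to a deformation of type $Q \cup \{w\}$ over $D[\delta]/\delta^2$. The lift has the form $(1 + \delta c)\rho_1$, where $c \in H^1_{Q \cup \{w\}}(W_1)$ and $\partial_w(c) \in D^{\times}$. At~$w$, both $W_1$ and $y_1$ are unramified, and $c(\gamma_w) = \partial_w(c) \theta_1(\sigma)$. Hence $\langle c, y_1 \rangle_w = a \varphi(\sigma) \partial_w(c)$, where $a \in \F_p^{\times}$ depends on the choice of~$\gamma_w$. Global reciprocity and~(\ref{eq:pair}) now give
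$$\sum_{v \in Q} \mu_v \partial_v(c) + a \varphi(\sigma) \partial_w(c) = 0.$$
A relation $\sum_{v \in Q} \mu_v z_v + \mu_w z_w = 0$ would give the same equation with $\mu_w$ in place of $a \varphi(\sigma)$. Since $\partial_w(c)$ is a unit, it would follow that $\varphi(\sigma) \in k$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:curved}]
We start from the empty set and add one prime at a time, in three stages.

First we kill the dual Selmer group. Let $y$ be a non-zero class in it. By (i) and~(ii), there are $h \in H$ and a regular $\sigma$ with $\tr(\theta(\sigma) y(h)) \ne 0$. After replacing $\sigma$ by $h \sigma$ if necessary, we have $\tr(\theta(\sigma) y(\sigma)) \ne 0$. At a prime $w$ with Frobenius~$\sigma$, the space $\LL_w^{\perp}$ consists of the unramified classes for which this trace vanishes. So adding $w$ lowers the dimension of the dual Selmer group.

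Next we arrange the spanning hypothesis of Lemma~\ref{lemma:kill}. If we add a prime $w$ with Frobenius~$\sigma$, then (S3) provides a Selmer class whose values on the inertia group at $w$ span the line $k \theta(\sigma)$. This inertia group lies in~$H$. By~(i), fewer than $n^2$ primes suffice. From now on, $g(Q) \ge 1$.

Finally we remove the relations. When $w$ is added, the map $\Rbar_{Q \cup \{w\}} \rightarrow \Rbar_Q$ kills~$z_w$, while $z_w \ne 0$ by~(S3). So forgetting $\mu_w$ embeds the space of linear relations for $Q \cup \{w\}$ in the space of linear relations for~$Q$. If the latter is non-zero, Lemma~\ref{lemma:kill} lets us choose $w$ so that this embedding is not surjective. This stage at most doubles~$|Q|$, and the total number of primes is bounded independently of~$N$.

It remains to bound their norms. At each step, we need a prime $w \notin S \cup Q$ with a given Frobenius $\sigma$ in $M(\zeta_{p^N})$, where $M/F$ is Galois, of bounded degree, and unramified outside $S \cup Q$. Put $P = p^N \prod_{v \in Q} q_v$. Adjoin to $M$ the square root of an integer of $F$ of norm $P^{O(1)}$ which is a uniformizer at each finite place of $S \cup Q$. Then all these places ramify in~$M$, and $M$ has discriminant $P^{O(1)}$. The subgroup $A$ of $\Gal(M(\zeta_{p^N})/F)$ generated by $\sigma$ and the central subgroup $\Gal(M(\zeta_{p^N})/M)$ is abelian, and its fixed field $M'$ lies in~$M$. Every character of $A$ is the product of a character of $\Gal(M/M')$ and one of $\Gal(M'(\zeta_{p^N})/M')$, so its conductor has norm $P^{O(1)}$. By a theorem of Weiss, in the form of~\cite[Thm.~1.1]{TZ}, there is an unramified prime with Frobenius $\sigma$ whose norm is bounded by a fixed polynomial in the discriminant of~$M'$, the largest norm of such a conductor, and $[M':\Q]^{[M':\Q]}$. Thus we may take $q_w = P^{O(1)}$. The number of steps is bounded, so~(1) follows.
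\end{proof}

\subsection{Betti Homology}

We use the following results on a regular algebraic cuspidal representation $\Pi$ of $\PGL_n(\A_F)$ of weight zero. It has an associated Galois representation $\rho_{\Pi}$ with determinant $\epsilon^{n(1-n)/2}$~\cite{HLTT,Sch}. At every $v \nmid p$, this representation is compatible with the local Langlands correspondence up to semisimplification, and is unramified if $\Pi_v$ is~\cite{Var}. If $v \mid p$ and $\Pi_v$ is unramified, it is crystalline at $v$ with Hodge--Tate weights $0,\ldots,n-1$~\cite[Thm.~1.2.1, Cor.~1.2.2]{AHTW}. (For real~$F$, apply the last result over a suitable imaginary quadratic extension in which $v$ splits.)

Let $Q$ be a set of Taylor--Wiles primes of level~$N$, and put $\Delta_Q = (\Z/p^N)^Q$, with basis the images of the~$\gamma_v$. Let $K(Q) \subset K$ be the subgroup which is Iwahori at the places of~$Q$. The ratio of the first two diagonal entries defines a surjection $K(Q) \rightarrow \Delta_Q$. For a quotient $\Delta$ of~$\Delta_Q$, let $K_{\Delta}$ be the kernel of $K(Q) \rightarrow \Delta$.

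\begin{lemma} \label{lemma:complex}
There are bounded minimal complexes $C_{\Delta}$ of finite free $\OL[\Delta]$-modules, on which the Hecke operators outside $S \cup Q$ act up to homotopy, such that:
\begin{enumerate}
\item $H_*(C_{\Delta})$ is a Hecke stable direct summand of $H_*(Y(K_{\Delta}),\OL)_{\m}$.
\item If $\Delta'$ is a quotient of~$\Delta$, then $C_{\Delta} \otimes_{\OL[\Delta]} \OL[\Delta'] \simeq C_{\Delta'}$. The complex $C_1$ for the trivial group computes $H_*(Y(K),\OL)_{\m}$. In particular, $C_{\Delta}$ has rank $\dim H_i(Y(K),k)_{\m}$ in degree~$i$.
\item Let $\psi: \Delta \rightarrow \Qbar_p^{\times}$ be a character. Every system of Hecke eigenvalues in $H_*(C_{\Delta} \otimes_{\psi} \Qbar_p)$ belongs to a cuspidal representation~$\Pi$, and $\rho_{\Pi}$ is a lift of $\rhobar$ of type $Q$ on which $\psi_v$ takes the value $\psi(\gamma_v)$.
\end{enumerate}
\end{lemma}

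\begin{proof}
The construction is that of~\cite[\S6]{KT} and~\cite[\S6.5]{ACC}; we recall why it applies. An element of order $p$ in $\PGL_n(F)$ would lift to one in $\GL_n(F)$, because $p \nmid n$, and there is none because $[F(\zeta_p):F] = p - 1 > n$. So all isotropy groups have order prime to~$p$, and $\Delta$ acts freely on the Borel--Serre compactification of $Y(K_{\Delta})$. Its chain complex is therefore perfect over $\OL[\Delta]$, compatibly with quotients of~$\Delta$. Let Hecke operators act by the transposes of their actions on cohomology. Localize at $\m$ and at the elements $U_{v,i} - \alpha_{v,1} \cdots \alpha_{v,i}$ for $v \in Q$, where the $U_{v,i}$ are the usual Iwahori operators, and take a minimal representative. This gives~(1) and the first assertion of~(2).

Since $q_v \equiv 1 \bmod p$, the Iwahori--Hecke algebra over $k$ is the group algebra of $X \rtimes S_n$, where $X$ is the cocharacter lattice. Since $p > n$, homology at hyperspecial level is the $S_n$-invariant part of homology at Iwahori level. The character $(\alpha_{v,i})_i$ of $X$ has trivial stabilizer in~$S_n$. So averaging over $S_n$ identifies its generalized eigenspace with the corresponding localization of the invariants (cf.~\cite[Lem.~6.25]{KT}). The projection $Y(K(Q)) \rightarrow Y(K)$ thus induces an isomorphism on localized homology over~$k$, and hence over~$\OL$. This proves~(2).

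By Franke's theorem~\cite{Fra}, a system of eigenvalues in characteristic zero which is not cuspidal comes from cuspidal representations of smaller general linear groups which are regular algebraic up to twist. It therefore has a reducible Galois representation (see~\cite[\S2.4]{ACC}). As $\rhobar$ is absolutely irreducible, the system in~(3) belongs to a cuspidal~$\Pi$, which is unramified outside $\n$ and~$Q$. For $v \in Q$, the Jacquet module of $\Pi_v$ contains a character of the torus whose components restrict on units to the characters given by $\psi, \psi^{-1}, 1, \ldots, 1$, and whose values on a uniformizer lift $\alpha_{v,1},\ldots,\alpha_{v,n}$. The results recalled above now give~(3).
\end{proof}

The second part of the next lemma follows the proof of~\cite[Lem.~3.1]{CGH}.

\begin{lemma} \label{lemma:base}
The space $H_*(Y(K),\OL)_{\m}[1/p]$ is non-zero and is concentrated in degrees $[q_0,q_0+l_0]$. If $p$ is large in terms of~$\pi$, then $H_{q_0+i}(Y(K),\OL)_{\m}$ is free of rank $\binom{l_0}{i}$ for every $i \in \Z$.
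\end{lemma}

\begin{proof}
Only cuspidal representations contribute, by Lemma~\ref{lemma:complex}. The contribution of $\Pi$ to degree $q_0 + i$ has dimension $\binom{l_0}{i} \dim (\Pi^{\infty})^K$~\cite[Lem.~3.14]{Clo}, and $\dim (\pi^{\infty})^K = 1$~\cite{JPSS}. This gives the first claim. The group $H_*(Y(K),\Z)$ is finitely generated, so it has no $p$-torsion for large~$p$. Finitely many cuspidal $\Pi \ne \pi$ contribute to $H_*(Y(K),\C)$. For each of them, strong multiplicity one~\cite{JS} gives a Hecke operator at some $v \nmid \n$ with different eigenvalues on $\Pi$ and~$\pi$. If $p$ is prime to these places and to the norms of these differences, then $\pi$ alone survives localization at~$\m$.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Take $p \ge 5$ large enough that $\OL$ is unramified over $\Z_p$ and Lemma~\ref{lemma:base} applies. Let $Q$ be given by Theorem~\ref{theorem:curved}, and put $r = |Q|$ and $g = g(Q)$. Call a vector $a \in \F_p^Q$ \emph{straight} if there is a $k$-algebra map $\Rbar_Q \rightarrow k[t]/t^3$ which sends $z_v$ to $a_v t$ for all $v \in Q$. We claim that there is a subspace $U \subset \F_p^Q$ of dimension $l_0 + 1$ which contains no non-zero straight vector.

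Choose generators $x = (x_1,\ldots,x_g)$ of the maximal ideal of~$\Rbar_Q$, and write
$$(z_v)_{v \in Q} = A(x) + B(x),$$
where $A, B: k^g \rightarrow k^Q$ are linear and homogeneous quadratic respectively. If $a$ is straight, by way of the map $x \mapsto \xi t + \xi' t^2$, then
\begin{equation} \label{eq:straight}
A(\xi) = a, \qquad A(\xi') + B(\xi) = 0.
\end{equation}
So $a$ lies in $V = A(k^g) \cap \F_p^Q$, and $\dim_{\F_p} V \le g \le r - l_0$. If $\dim V < r - l_0$, we take any $U$ with $U \cap V = 0$. Otherwise, $A$ is an isomorphism from $k^g$ to $V \otimes k$. Since $l_0 > 0$, there is a non-zero linear form $\mu$ on $k^Q$ which vanishes on~$V$. The $z_v$ are linearly independent, so the quadratic form $\mu \circ B$ is non-zero. Choose $a_0 \in V$ with $\mu(B(A^{-1} a_0)) \ne 0$. By~(\ref{eq:straight}), no non-zero multiple of $a_0$ is straight. We take for $U$ the sum of $\F_p a_0$ and a complement to $V$ in~$\F_p^Q$. This proves the claim.

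Lift $U$ to a free direct summand of $\Hom(\Delta_Q,\Z/p^N)$, and let $\Delta \simeq (\Z/p^N)^{l_0+1}$ be the dual quotient of~$\Delta_Q$. Put $K_N = K_{\Delta}$. Its index in $K$ is at most $\prod_{v \in Q} q_v^{n^2} = p^{O(N)}$. By Lemmas~\ref{lemma:complex} and~\ref{lemma:base}, the complex $C_{\Delta}$ vanishes below degree $q_0$, and has ranks $1$ and $l_0$ in degrees $q_0$ and $q_0+1$. Hence
$$T := H_{q_0}(C_{\Delta}) \simeq \OL[\Delta]/(f_1,\ldots,f_{l_0}),$$
with each $f_i$ in the maximal ideal. Write $k[\Delta] = k[[s_0,\ldots,s_{l_0}]]/(s_0^{p^N},\ldots,s_{l_0}^{p^N})$. The quotient of $k[[s_0,\ldots,s_{l_0}]]$ by lifts of the $f_i$ has positive dimension, so its quotient by the $p^N$th power of its maximal ideal has length at least~$p^N$. It follows that
$$\dim_k T/\varpi T \ge p^N.$$

It remains to show that $T$ has rank one over~$\OL$. The trivial character of $\Delta$ occurs once in $T \otimes \Qbar_p$, by Lemma~\ref{lemma:base}. Suppose that a character $\psi$ of order $p^j > 1$ occurs. Write $\psi(\gamma_v) = \zeta^{a_v}$, where $\zeta$ has order~$p^j$. By the choice of~$\Delta$, the reduction $a \in \F_p^Q$ of $(a_v)$ is a non-zero vector of~$U$. Since $T$ is a cyclic $\OL[\Delta]$-module, each Hecke operator acts on it through an element of $\OL[\Delta]$. The Hecke eigenvalues on the $\psi$-eigenspace therefore lie in $\OL[\zeta]$. By Lemma~\ref{lemma:complex} and Carayol's theorem on fields of definition~\cite{Car}, we obtain a map $R_Q \rightarrow \OL[\zeta]$ with $\psi_v \mapsto \zeta^{a_v}$. As $\OL$ is unramified and $p \ge 5$, we have
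$$\OL[\zeta]/(\zeta-1)^3 = k[t]/t^3, \qquad t = (\zeta - 1) - (\zeta-1)^2/2,$$
and $z_v$ maps to $a_v t$. So $a$ is straight, which contradicts the choice of~$U$.
\end{proof}

For a general admissible prime, the lowest homology group need not be cyclic. In that case we patch, and count cusp forms by means of Monsky's theorem. Let $G = \Z_p^r$. A \emph{flat of codimension $e$} is the set of finite order characters $\psi$ of $G$ with $\psi(\beta_i) = \zeta_i$ for $i \le e$, where $\beta_1,\ldots,\beta_e$ is part of a basis of $G$ and the $\zeta_i$ are given $p$-power roots of unity. The theorem says that the finite order characters which kill a given ideal of $\Z_p[[G]]$ form a finite union of flats (\cite[\S2]{Mon}; see also~\cite{Ser1}).

\begin{proof}[Proof of Theorem~\ref{theorem:all}]
For each~$N$, choose $Q_N$ as in Theorem~\ref{theorem:curved}. We pass to subsequences freely, and so assume that $r = |Q_N|$ and $g = g(Q_N)$ are constant. Let $\gamma_1,\ldots,\gamma_r$ be the standard basis of~$G$. Identify $\Delta_{Q_N}$ with $G/p^N$, and let $C^{(N)}$ be the corresponding complex of Lemma~\ref{lemma:complex}. Its ranks do not depend on~$N$; let $b$ be their sum. We choose bases in which $C^{(N)} \otimes_{\OL[G/p^N]} \OL$ is independent of~$N$.

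The ring $R_{Q_N}$ is topologically generated by traces of Frobenius elements~\cite{Car}. So there is a surjection
$$R_{\infty} = \OL[[x_1,\ldots,x_g]] \rightarrow R_{Q_N}$$
which sends each $x_i$ to such a trace minus a constant. Let $P_{N,i} \in \OL[G/p^N][X]$ be the characteristic polynomial of a chain endomorphism of $C^{(N)}$ which represents the corresponding Hecke operator minus the same constant. It is monic of degree~$b$. Let $u_{N,1},\ldots,u_{N,r} \in R_{\infty}$ be lifts of the~$\psi_v$. Lift the $P_{N,i}$ and the differentials of $C^{(N)}$ to $\OL[[G]]$. By compactness, we may assume that all these data converge. In the limit, we obtain a bounded complex $C_{\infty}$ of finite free $\OL[[G]]$-modules, monic polynomials $P_i \in \OL[[G]][X]$, and a local map $\OL[[G]] \rightarrow R_{\infty}$, $\gamma_j \mapsto u_j$. By Theorem~\ref{theorem:curved}(3), the elements $\log u_j$ are linearly independent in the largest short quotient of~$R_{\infty}$.

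We first bound the homology in characteristic zero. Let $\Psi$ be the set of finite order characters $\psi$ of $G$ such that $C^{(N)} \otimes_{\psi} \Qbar_p$ has non-zero homology for infinitely many~$N$. For such $\psi$ and~$N$, Lemma~\ref{lemma:complex} gives a point $\xi_N: R_{\infty} \rightarrow \Qbar_p$ such that $\xi_N(u_{N,j}) = \psi(\gamma_j)$ and $\xi_N(x_i)$ is a root of $\psi(P_{N,i})$. These roots lie in the maximal ideal of one finite extension of~$\Q_p$, so a subsequence of the $\xi_N$ converges. Its limit is a point over $\psi$ of the ring
$$R' = R_{\infty}/(P_1(x_1),\ldots,P_g(x_g)).$$
This ring is finite over $\Z_p[[G]]$, because the $P_i$ are monic. Thus every $\psi \in \Psi$ kills the ideal $J = \ker(\Z_p[[G]] \rightarrow R')$.

Suppose that the characters which kill $J$ include a flat of codimension $e \le l_0$. The ideal $I \subset \Z_p[[G]]$ of this flat contains~$J$, and its quotient has dimension $r - e + 1$. Therefore
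$$g + 1 = \dim R_{\infty} \ge \dim R' = \dim \Z_p[[G]]/J \ge r - e + 1 \ge r - l_0 + 1 \ge g + 1.$$
So equality holds throughout, $e = l_0$ and $R' = R_{\infty}$. Then $J$ is prime, and $J = I$. Since $l_0 > 0$, some element $\beta = \prod \gamma_j^{a_j}$, with the $a_j$ not all divisible by~$p$, has image of $p$-power order in $R_{\infty}^{\times}$. Its image in the domain $R_{\infty}/\varpi$ is then~$1$, so $\sum a_j \log u_j = 0$. This is a contradiction. By Monsky's theorem, $\Psi$ is contained in finitely many flats of codimension greater than~$l_0$. Consequently, for each $m$ and all $N$ large in terms of~$m$,
\begin{equation} \label{eq:upper}
\mathrm{rank}_{\OL} H_* \bigl( C^{(N)} \otimes \OL[G/p^m] \bigr) \le b \cdot \# \{ \psi \in \Psi : \psi^{p^m} = 1 \} = O\bigl( p^{m(r - l_0 - 1)} \bigr).
\end{equation}

We now bound the homology modulo $\varpi$ from below. As in~\cite{KT,ACC}, localize $C_{\infty}$ at the augmentation ideal of $\OL[[G]]$. By Lemma~\ref{lemma:base}, the result is quasi-isomorphic to a non-zero minimal complex in degrees $[q_0,q_0+l_0]$. Over a regular local ring, the homology of such a complex has codimension at most $l_0$~\cite[Lem.~6.2]{CG}. Hence the homology of $\overline{C} = C_{\infty}/\varpi$ has dimension $f \ge r - l_0$ over $k[[G]] = k[[s_1,\ldots,s_r]]$.

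Let $E$ be a finitely generated $k[[G]]$-module of dimension~$e$. Then $E \otimes k[G/p^m]$ has length $\gg p^{me}$, by the theory of the Hilbert--Samuel polynomial. Also, each group $\Tor_i(E,k[G/p^m])$ has length $O(p^{me})$. Indeed, these groups are the Koszul homology of $E$ for $s_1^{p^m},\ldots,s_r^{p^m}$. After extending $k$ and making a linear change of variables, $s_1,\ldots,s_e$ is a system of parameters for~$E$, and the total length is at most $2^{r-e} p^{me}$ times the total length of the Koszul homology for $s_1,\ldots,s_e$. Apply these estimates to the spectral sequence
$$\Tor_i(H_j(\overline{C}),k[G/p^m]) \Rightarrow H_{i+j}(\overline{C} \otimes k[G/p^m]),$$
and take the least $j$ for which $H_j(\overline{C})$ has dimension~$f$. The term with $i = 0$ has length $\gg p^{mf}$, and the terms which map to it have length $O(p^{m(f-1)})$. Since $\overline{C} \otimes k[G/p^m] = C^{(N)} \otimes k[G/p^m]$ for large~$N$, we find that
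\begin{equation} \label{eq:lower}
\dim_k H_* \bigl( C^{(N)} \otimes k[G/p^m] \bigr) \gg p^{m(r - l_0)}.
\end{equation}
By the universal coefficient theorem, the left sides of (\ref{eq:lower}) and~(\ref{eq:upper}) differ by twice the dimension of the $\varpi$-torsion in $H_*(C^{(N)} \otimes \OL[G/p^m])$. As $r - l_0 \ge g \ge 1$, this difference tends to infinity with~$m$. The theorem follows from Lemma~\ref{lemma:complex}(1).
\end{proof}

To deduce Corollary~\ref{cor:main}, we need a supply of admissible primes.

\begin{lemma} \label{lemma:sym}
Let $\ell$ be a prime which splits completely in~$F$, and let $f$ be a newform of weight two on $\Gamma_0(\ell)$. Then $\Sym^{n-1} f$ defines a regular algebraic cuspidal representation $\pi$ of $\PGL_n(\A_F)$ of weight zero. If $p > 2n$ is unramified in~$F$, $p \ne \ell$, and $\ell$ has order greater than $n$ modulo~$p$, then every $\lambda \mid p$ is admissible for~$\pi$.
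\end{lemma}

\begin{proof}
The form $f$ has a base change to every totally real field~\cite{Die}, and all symmetric powers of a non-CM regular algebraic Hilbert cusp form are automorphic~\cite{NT}. If $F$ is imaginary, we then make a quadratic base change~\cite{AC}. The result is cuspidal, being a twist of the Steinberg representation above~$\ell$. In the unitary normalization, it has weight zero and trivial central character. Its residual representation is $\Sym^{n-1} \rhobar_f|_{G_F}$. Condition~(\ref{h:p}) is clear.

Since $p \nmid \ell - 1$, the representation $\rhobar_f$ is irreducible~\cite{Maz}. It is ramified at $\ell$ by level lowering~\cite{Rib}, so inertia at $\ell$ acts through non-trivial unipotent matrices. By Dickson's classification, the conjugates of these matrices generate a group conjugate to $\SL_2(\F_q)$ for some power $q$ of~$p$, and the projective image is $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$. All the inertia groups at $\ell$ lie in $G_{F(\zeta_p)}$, so the image of $G_{F(\zeta_p)}$ contains $\SL_2(\F_q)$.

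As $p > 2n$, the $\SL_2(\F_p)$-module $M_n(\overline{k})$ is the sum of the distinct irreducible modules $\Sym^{2i}$ for $0 \le i < n$, and a generator of the diagonal torus has distinct eigenvalues on $\Sym^{n-1}$. The span in~(\ref{h:big}) is therefore a submodule which contains the diagonal matrices. These meet every summand, so~(\ref{h:big}) holds. The abelianization of the projective image of $G_F$ has order at most two, while $[F(\zeta_p):F] = p - 1 > 2$. This gives~(\ref{h:tau}). Finally, for $v \mid \ell$, inertia acts on $\rhobar$ through a regular unipotent element, and its invariants in $W(1)$ are $\bigoplus_{i=2}^{n} k(i)$. Our assumption on the order of $\ell$ gives~(\ref{h:local}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $p > 2n$ be unramified in~$F$. The Galois closure of $F$ is linearly disjoint from $\Q(\zeta_p)$, so there is a prime $\ell > 13$ which splits completely in $F$ and is a primitive root modulo~$p$. There is a newform of weight two on $\Gamma_0(\ell)$, and Theorem~\ref{theorem:all} applies by Lemma~\ref{lemma:sym}. If we instead fix one split prime $\ell > 13$ and one newform~$f$, then all primes of large residue characteristic are admissible, and Theorem~\ref{theorem:main} applies.

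Now let $F = \Q$ and $n \ge 3$, so that $q_0 = \lfloor n^2/4 \rfloor$. The determinant maps the preimage of $K_N$ in $\GL_n(\widehat{\Z})$ onto $\widehat{\Z}^{\times}$. So $Y(K_N)$ is the quotient of the symmetric space by a single congruence subgroup of $\PGL_n(\Z)$. Let $\Gamma$ be the preimage of this subgroup in $\SL_n(\Z)$; it has index at most $p^{CN}$. As $p$ is odd, $H_*(Y(K_N),\Z_p)$ is a direct summand of $H_*(\Gamma,\Z_p)$. Since $p^N - 1 \ge p^{N/2}$, we may take $c = 1/(2C)$.
\end{proof}

\end{document}
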